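\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,mathtools,enumitem,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\spr}{spr}

\title[An entropic variational principle for polynomials]{An entropic variational principle \\ for large deviations of polynomials}
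\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a polynomial of bounded degree, with coefficients of arbitrary signs, in independent Bernoulli variables of mean $p$. We determine $\log \Pr(f \ge t)$ up to a factor of $1\pm\eps$ and an explicit shift of $t$. The answer is a variational problem that supplements the na\"ive mean-field approximation with a term recording the entropy of a randomly placed planted set. The constants depend only on $\eps$ and the degree, and neither low complexity of the gradient nor entropic stability is assumed. The main step shows that every event in the biased cube supports a measure of nearly minimal relative entropy that satisfies a dimension-free Poincar\'e inequality after thinning. As an application, we find the asymptotics of the logarithmic upper-tail probability of the number of induced copies of every connected, irregular graph with maximum degree $\Delta$ in $G_{n,p}$, in a range of densities that extends polynomially below $n^{-1/\Delta}$.
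\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a finite set, let $p \in (0,1/2]$, and let $X=(X_i)_{i \in V}$ be independent Bernoulli variables with mean $p$. We identify $X$ with the random subset of $V$ that it indicates. Many statistics of random discrete structures have the form $f(X)$ for a multilinear polynomial $f$ of bounded degree. If $V$ is the edge set of $K_n$, then $X$ is the random graph $G_{n,p}$, and the examples include the number $X_H$ of copies of a fixed graph $H$ and the number $Y_H$ of its induced copies. Our aim is to find the first-order asymptotics of $\log \Pr(f(X) \ge t)$ for a general polynomial $f$. Since $f$ may be replaced with $-f$, this includes lower tails.

For polynomials with nonnegative coefficients, Janson's inequality~\cite{Jan} controls the lower tail. The upper tail has proved much harder. The general inequality of Kim and Vu~\cite{KV} is usually far from tight. For $X_H$, Janson, Oleszkiewicz, and Ruci\'nski~\cite{JOR} determined the exponent up to a factor of $\log(1/p)$, a gap later closed for triangles and larger cliques in~\cite{Cha,DK}. Two general methods are known to deliver the leading constant.

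The first is the theory of nonlinear large deviations, initiated by Chatterjee and Dembo~\cite{CD} and developed in~\cite{Aug,Aus19,CDP,Eld}. It shows that, if $f$ has low complexity in a suitable sense, then the tail is described by the cheapest product measure under which the deviation is typical. This is the \emph{na\"ive mean-field approximation}. Kozma and Samotij~\cite{KS} established it for lower tails by a different argument, and Kwan and Pham~\cite{KP} recently found the Poisson correction that lower tails require at critical densities.

The second method is due to Harel, Mousset, and Samotij~\cite{HMS}; see also~\cite{BB,BaKa}. It shows that an upper tail is caused by the appearance of a small \emph{seed}, a set whose presence raises the conditional expectation of $f$. It gives a sharp answer under \emph{entropic stability}, the assumption that there are too few minimal seeds for their number to affect a union bound.

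Both methods describe the deviation by a single product measure, and this description is not always correct. Cohen Antonir~\cite{Coh}, for induced $4$-cycles, and Cohen Antonir, Harel, Mousset, and Samotij~\cite{CHMS}, for copies of irregular graphs, found regimes in which the number of possible locations of a seed changes the leading term. Their variational problems subtract an entropy from the cost of planting. The form of this correction, and the proofs, rest on a detailed description of the seeds of the problem at hand. We show that an entropic correction of one fixed form is valid for all polynomials, and that it can be justified without knowing what the seeds look like.

We need some notation. The function $f$ is evaluated on $[0,1]^V$ by multilinearity, and $f(p)$ is its value at the constant vector, so that $f(p) = \Ex f(X)$. We write $\partial_T f$ for the mixed derivative in the variables of $T \subseteq V$, and $f_S$ for the polynomial obtained by setting the variables of $S$ to $1$. Let $i_p(x) \coloneqq x \log \frac xp + (1-x)\log\frac{1-x}{1-p}$.

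\begin{definition}[strategies]
Let $K \ge 2$. A \emph{$K$-plan} is a pair $(S,z)$, where $S \subseteq V$ and $z \in [0,1]^V$ satisfies $z_i = 1$ for $i \in S$ and $z_i \le Kp$ for $i \notin S$. We put $I(S,z) \coloneqq \sum_{i \notin S} i_p(z_i)$. A \emph{$K$-strategy} is a finitely supported probability distribution $\sigma$ on $K$-plans. Its \emph{spread} and \emph{cost} are
\[
\spr(\sigma) \coloneqq \max_{T \subseteq V} \log \frac{\sigma(T \subseteq S)}{p^{|T|}}, \qquad
\cost(\sigma) \coloneqq \spr(\sigma) + \max I(S,z) + \max |S| \log (2K),
\]
where the last two maxima are over the plans of $\sigma$, that is, over its support.
\end{definition}

A strategy plants a random set $S$ and tilts the other coordinates. If $S$ is deterministic, the spread equals the usual price $|S|\log(1/p)$. If $S$ is uniform on a family $\cS$ of $s$-element sets, then a choice of $T \in \cS$ contributes $s \log(1/p) - \log|\cS|$, which is the kind of expression found in~\cite{CHMS}. The smaller sets $T$ account for the possibility that a part of $S$ is less likely to appear than this count suggests. The last term of the cost is only an $\eps$-fraction of the tail exponent for the strategies that we construct.

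\begin{definition}[the entropic variational problem]
Let $\Psi_L(t)$ be the infimum of $\cost(\sigma)$ over all $K$-strategies $\sigma$ with $2 \le K \le L$ whose plans all satisfy $f(z) \ge t$.
\end{definition}

Some error term is unavoidable, because a deviation can also be produced by many small, scattered clusters of correlated variables. The following quantity measures their effect.

\begin{definition}[the cluster radius]\label{def:rho}
For $j \ge 1$ and $b>0$, let $\cK_j(b)$ be the set of real vectors $\kappa$, indexed by the $j$-element subsets of $V$, such that
\[
\max_T |\kappa_T| \le p^j, \qquad \sum_T \kappa_T^2 \le b p^j, \qquad \max_{i \in V} \sum_{T \ni i} \kappa_T^2 \le p^{j+1}.
\]
Given vectors $\kappa^1, \dotsc, \kappa^l$ of orders $j_1, \dotsc, j_l$, let
\[
\Lambda_f(\kappa^1, \dotsc, \kappa^l) \coloneqq \sum_{T_1, \dotsc, T_l \text{ pairwise disjoint}} \partial_{T_1 \cup \dotsb \cup T_l} f(p) \cdot \kappa^1_{T_1} \dotsm \kappa^l_{T_l}.
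\]
For $q \ge 1$, the \emph{cluster radius} $\rho_q(f)$ is the maximum of $|\Lambda_f(\kappa^1, \dotsc, \kappa^l)|$ over all $l \ge 1$, all orders, and all $\kappa^s \in \cK_{j_s}(q)$ such that either $j_1 \ge 2$ or $\kappa^1 \in \cK_1(1)$.
\end{definition}

The last restriction excludes the first-order effect of tilting, which is accounted for exactly by $\Psi_L$. Our main result is the following.

\begin{theorem}\label{thm:main}
For all $d \ge 1$ and $\eps \in (0,1/4)$ and every $L \ge L_0(d,\eps)$, there is a constant $C = C(d,\eps,L)$ such that the following holds for all $V$, all $p \in (0,1/2]$, every polynomial $f$ of degree at most $d$, and every real $t$. If $q \coloneqq -\log \Pr(f(X) \ge t)$ satisfies $C \le q < \infty$ and $\rho \coloneqq \max_{|S| \le q} \rho_q(f_S)$, then
\[
(1-\eps) \cdot \Psi_L(t - C\rho) \le -\log \Pr\bigl(f(X) \ge t\bigr) \le (1+\eps) \cdot \Psi_L(t + C\rho).
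\]
\end{theorem}

Thus the entropic variational problem gives the first-order asymptotics whenever $\rho$ is negligible compared with the deviation $t - f(p)$. Since $\rho$ increases with $q$, this can be checked with any upper bound on $q$. There is also a simple second-moment test. Let $\bar f$ be obtained from $f$ by replacing the coefficient of each monomial with its absolute value, and let $w_j \coloneqq \sum_{|T|=j} p^j (\partial_T \bar f(p))^2$. We shall see that
\begin{equation}\label{eq:simple}
\rho_q(f) \le C_d \Bigl(\sqrt{w_1} + \sqrt{q (w_2 + \dotsb + w_d)}\Bigr).
\end{equation}
If $f$ has nonnegative coefficients, then $w_j$ is, up to a constant factor, the part of $\Var f(X)$ carried by the $j$th Fourier level.

Unlike~\eqref{eq:simple}, the radius itself sees cancellations. For the signed triangle count $\sum_{\triangle}\prod_{e \in \triangle}(X_e - 1/2)$ in $G_{n,1/2}$, the Cauchy--Schwarz inequality gives $\rho = O(\sqrt q\, n^{3/2})$. Suppose that $n^{9/4} \ll t \ll n^3$, which is the range where planting a clique is cheaper than the Gaussian exponent $t^2/n^3$. Then $q = O(t^{2/3})$, and so $\rho = o(t)$.

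Theorem~\ref{thm:main} does not give the leading constant when $\rho$ is comparable to the deviation, and the formula can then be wrong. For example, let $f = \sum_i X_iX_i'$ have mean $\lambda \to \infty$, let $p \to 0$, and let $t = 2\lambda$. Then $q \sim (2\log 2-1)\lambda$, whereas $\Psi_L(t) \ge (2-o(1))\lambda$, as a plan with $I(S,z) = O(\lambda)$ must plant about $\lambda$ pairs. Here $\rho = \Theta(\lambda)$.

\subsection{Arbitrary events}

The upper bound on the probability is a special case of a statement about all events. It applies equally to joint deviations of several polynomials and to deviations under side constraints. We write $\mu$ for the law of $X$.

\begin{theorem}\label{thm:events}
For all $d \ge 1$ and $\eps \in (0,1/4)$, there is a constant $C$ such that the following holds. Let $K \ge 2$ and $q \ge C$, and suppose that $\cA \subseteq \{0,1\}^V$ satisfies $\mu(\cA) \ge e^{-q}$. Then there are $L \in [K, K^C]$ and an $L$-strategy of cost at most $(1+\eps)q$ with the following property. For each of its plans $(S,z)$, some probability measure $\nu$ on $\cA$ has mean $z$ and satisfies
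\begin{equation}\label{eq:events}
|\Ex_\nu f - f(z)| \le C L^d \rho_q(f_S) \qquad \text{for every $f$ of degree at most $d$.}
\end{equation}
\end{theorem}

\subsection{Induced subgraph counts}

In general, evaluating $\Psi_L$ is a combinatorial problem in its own right. We carry this out for induced copies of irregular graphs. Sharp upper tails for induced counts were obtained in~\cite{CDP}, in a range where the mean-field approximation holds, and for the $4$-cycle in~\cite{Coh}. Theorem~\ref{thm:induced} below is the induced counterpart of \cite[Theorem~1.3]{CHMS}.

Let $H$ be a connected, irregular graph with maximum degree $\Delta$. Let $\cJ$ be the family of bipartite subgraphs $H[A,N(A)]$, where $A$ is a nonempty independent set of vertices of degree $\Delta$, and let $r$ be the largest ratio $|A|/|N(A)|$. Then $r<1$, see \cite[Lemma~3.1]{CHMS}. Write $\alpha_J^*$ for the fractional independence number of $J$, and let $m(H) \coloneqq \max_{J \subseteq H} e_J/v_J$. Following~\cite{CHMS}, put
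\[
\eps_H \coloneqq \min\left\{\frac{v_J - \alpha_J^* - e_J/\Delta}{e_J - r\Delta\alpha_J^*} : J \subseteq H,\ e_J > r\Delta\alpha_J^*\right\} \in (0,\infty],
\qquad
p_H \coloneqq \max\bigl\{n^{-1/m(H)}, n^{-1/\Delta-\eps_H}\bigr\},
\]
and $M \coloneqq \max\{n(np^\Delta)^r, n^2p^\Delta\}$. Call $G \subseteq K_n$ an \emph{induced $\delta$-seed} if $\Ex[Y_H \mid G \subseteq G_{n,p}] \ge (1+\delta)\Ex Y_H$, and, with the convention $X_\varnothing = 1$, define
\[
\psi(\delta) \coloneqq \min\Bigl\{\max_{F \subseteq G} \log \frac{1}{\Ex X_F} : G \text{ is an induced $\delta$-seed with } e_G \le M\sqrt{\log(1/p)}\Bigr\}.
\]

\begin{theorem}\label{thm:induced}
Let $H$ be a connected, irregular graph, let $\gamma>0$, and let $0<\eps<\min\{\delta,1/4\}$. If $p_H n^{\gamma} \le p \ll 1$ and $n$ is sufficiently large, then
\[
(1-\eps) \cdot \psi(\delta-\eps) \le -\log\Pr\bigl(Y_H \ge (1+\delta)\Ex Y_H\bigr) \le (1+\eps) \cdot \psi(\delta+\eps),
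\]
and the middle term is $\Theta(M\log(1/p))$.
\end{theorem}

\subsection{Moment estimates for chaoses}

The forms in Definition~\ref{def:rho} are biased versions of the norms that Lata\l a~\cite{Lat} and Adamczak and Lata\l a~\cite{AL} introduced to estimate moments of polynomial chaoses. Meller~\cite{Mel} recently proved that those norms give two-sided bounds in every degree for symmetric variables with regularly growing moments, and Dai and Wang~\cite{DW} proved concentration inequalities adapted to sparse variables. Such estimates lose constant factors and do not separate the mean-field contribution from the rest. In Theorem~\ref{thm:main}, constants are lost only in the cluster terms.

\section{Proof overview}

\subsection{Lower bounds}

Given a strategy, we average the densities of its product measures, each restricted to the part of the tail event where its likelihood ratio is typical. The spread controls the second moment of this average, and the Cauchy--Schwarz inequality gives the lower bound. The details are in Section~\ref{sec:lower}.

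\subsection{Upper bounds}

The measure $\mu(\cdot \mid \cA)$ may have strong correlations, so we replace it with a better one. Among measures $\nu$ on $\cA$, we minimise the relative entropy minus four times the relative entropy of a small random set of coordinates. We also allow coordinates to be set to $1$ at a fixed price. By Shearer's inequality, the subtracted term is a small fraction of the first, so the optimiser has nearly minimal relative entropy. Its optimality forces a Poincar\'e inequality for a thinned sample from $\nu$, and a related inequality after conditioning on a few coordinates. Applied to Appell polynomials, these inequalities place the cumulants of $\nu$ in dilates of the sets $\cK_j(q)$. This is done in Section~\ref{sec:extremal}.

This argument produces one plan, and we need a well-spread distribution of plans. If there were none, then by duality all suitable plans could be covered by a cheap family of sets. We use this family to delete at most half of $\cA$, in such a way that the optimiser for the remainder cannot be covered. This contradiction is derived in Section~\ref{sec:upper}.

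Several ingredients have precedents. Austin~\cite{Aus18} used entropy functionals to split measures on product spaces into concentrated pieces. Fixing coordinates at a price is how spread and global families are found in~\cite{ALWZ,KLLM}. The inequality satisfied by our optimiser is a form of entropic independence~\cite{AJKPV}, and we use its Brascamp--Lieb dual as in~\cite{CC}. Appell polynomials appear alongside Poincar\'e inequalities in recent work on log-concave measures~\cite{BK,LZ}. The duality between spread measures and covers is due to Talagrand~\cite{Tal}, see also~\cite{FKNP}.

\section{Preliminaries}

\subsection{Notation and basic facts}

We write $X_T \coloneqq \prod_{i \in T} X_i$ and use the same convention for other vectors indexed by elements. The product measure with mean $z$ is denoted by $\mu_z$. Polynomials have degree at most $d$, and $C$ denotes a constant depending only on $d$, unless stated otherwise. Let $\hat\rho_q(f)$ be defined like $\rho_q(f)$, but without the restriction on $\kappa^1$. Both are seminorms in $f$, and $\rho_q \le \hat\rho_q$.

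\begin{lemma}\label{lem:rho}
Inequality~\eqref{eq:simple} holds, and
\[
\hat\rho_q(f) \le C \min\Bigl\{\bar f(p),\ \bigl(q \cdot \bar f(p) \cdot \max_{T \neq \varnothing}\partial_T \bar f(p)\bigr)^{1/2}\Bigr\}.
\]
\end{lemma}

\begin{proof}
Expand $f$ into monomials and use $|\kappa^s_T| \le p^{|T|}$ for $s \ge 2$. This gives
\[
|\Lambda_f(\kappa^1, \dotsc, \kappa^l)| \le d^d \sum_{|T|=j_1} |\kappa^1_T| \cdot \partial_T \bar f(p).
\]
If $\kappa^1 \in \cK_{j_1}(b)$, the sum is at most $\sqrt{b w_{j_1}}$, which proves~\eqref{eq:simple}. The sum is also at most $\sum_T p^{|T|}\partial_T\bar f(p) \le 2^d \bar f(p)$. The last inequality also shows that $w_j \le 2^d \bar f(p) \max_{T \ne \varnothing}\partial_T\bar f(p)$.
\end{proof}

We shall use the standard inequality $i_p(x) \ge (\sqrt x - \sqrt p)^2$.

\begin{lemma}\label{lem:plan}
If $q \ge 1$ and $(S,z)$ is a $K$-plan with $I(S,z) \le 2q$, then
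\[
|f(z) - f_S(p)| \le CK^d\hat\rho_q(f_S) \qquad\text{and}\qquad \Ex_{\mu_z}|f - f(z)| \le CK^d\rho_q(f_S).
\]
\end{lemma}

\begin{proof}
We may work on $V \setminus S$ and assume that $f = f_S$. Let $y \coloneqq z-p$. Then $|y_i| \le Kp$ and $y_i^2 \le 4Kp \cdot i_p(z_i)$, so $y \in 3K \cdot \cK_1(q)$. The first assertion follows from the expansion $f(z) - f(p) = \sum_{l \ge 1} \Lambda_f(y, \dotsc, y)/l!$, where $y$ is repeated $l$ times.

For the second, let $h$ be the sign of $f - f(z)$ and let $\gamma_T \coloneqq \Ex_{\mu_z}[h \cdot (X-z)_T]$. Then
\[
\Ex_{\mu_z}|f-f(z)| = \sum_{T \neq \varnothing} \partial_T f(z) \gamma_T = \sum_{j \ge 1}\sum_{l \ge 0} \frac{1}{l!}\Lambda_f(\gamma^{(j)}, y, \dotsc, y),
\]
where $\gamma^{(j)} \coloneqq (\gamma_T)_{|T|=j}$. We have $|\gamma_T| \le (2Kp)^{|T|}$, and Bessel's inequality gives $\sum_{|T|=j}\gamma_T^2 \le (Kp)^j$. For $i \notin T$, we have $\gamma_{T \cup \{i\}} = z_i(1-z_i)\Ex_{\mu_z}[\partial_i h \cdot (X-z)_T]$ and $|\partial_i h| \le 2$. Hence, by Bessel's inequality again, $\sum_{|T|=j,\, T \ni i}\gamma_T^2 \le 4(Kp)^{j+1}$. Thus $\gamma^{(j)} \in (2K)^j \cK_j(1)$, and the assertion follows.
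\end{proof}

\subsection{Relative entropy}

Let $\nu$ and $\nu'$ be probability measures on $\{0,1\}^U$, where $U \subseteq V$. We write $D(\nu' \,\|\, \nu)$ for the relative entropy and $\nu_R$ for the marginal on $R \subseteq U$, and we keep the letter $\mu$ for its marginal on $U$. Let
\[
D_\theta(\nu' \,\|\, \nu) \coloneqq \Ex_R D(\nu'_R \,\|\, \nu_R),
\]
where $R$ contains each element of $U$ independently with probability $\theta$. The following facts are standard.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} For $\phi \colon \{0,1\}^U \to [-\infty,\infty)$, we have $\log \Ex_\nu e^\phi = \max_{\nu'}\{\Ex_{\nu'}\phi - D(\nu' \,\|\, \nu)\}$.
\item\label{E2} If $\nu'(B)=1$, then $D(\nu' \,\|\, \nu) \ge \log(1/\nu(B))$, with equality for $\nu' = \nu(\cdot \mid B)$.
\item\label{E3} Order $U$ and let $u_i \coloneqq \Ex_\nu[X_i \mid X_j : j<i]$. Then $D(\nu \,\|\, \mu) = \sum_i \Ex_\nu i_p(u_i) \ge \sum_i i_p(\Ex_\nu X_i)$.
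\item\label{E4} (Shearer's inequality.) $D_\theta(\nu \,\|\, \mu) \le \theta D(\nu \,\|\, \mu)$.
\end{enumerate}

\subsection{Cumulants and Appell polynomials}

Let $(\xi_i)_{i \in U}$ be bounded random variables, and let $(s_i)_{i \in U}$ be commuting formal variables with $s_i^2=0$. Put $\mathcal{E} \coloneqq \prod_i (1+s_i\xi_i)$. The joint cumulants $\kappa_T$ and the Appell polynomials $P_T$ are defined by
\[
\log \Ex\mathcal{E} = \sum_{T \neq \varnothing}\kappa_T s_T \qquad\text{and}\qquad \frac{\mathcal{E}}{\Ex\mathcal{E}} = \sum_T P_T s_T.
\]
Thus $\Ex\xi_T = \sum_\pi \prod_{B \in \pi}\kappa_B$, where $\pi$ ranges over the partitions of $T$. Each $P_T$ is a multilinear polynomial in $(\xi_i)_{i \in T}$, and $P_\varnothing = 1$. For $i \notin T$,
\begin{equation}\label{eq:appell}
\Ex P_{T \cup \{i\}} = 0, \qquad \frac{\partial P_{T \cup \{i\}}}{\partial \xi_i} = P_T, \qquad \kappa_{T \cup \{i\}} = \Ex[\xi_i P_T].
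\end{equation}
Indeed, the first identity is clear, and the second follows from $\partial\mathcal{E}/\partial\xi_i = s_i\mathcal{E}$. For the third, let $\mathcal{E}'$ be the product without its $i$th factor and note that $\log\Ex\mathcal{E} = \log\Ex\mathcal{E}' + s_i\Ex[\xi_i\mathcal{E}']/\Ex\mathcal{E}'$.

\subsection{Covers}

A family $\cG$ \emph{covers} $\cS$ if every member of $\cS$ contains a member of $\cG$. The spread of a distribution on sets is defined as for strategies.

\begin{lemma}\label{lem:cover}
Let $\cS$ be a family of sets of size at most $s$. If every probability distribution on $\cS$ has spread at least $a$, then $\cS$ is covered by a family $\cG$ with $\sum_{T \in \cG}p^{|T|} \le 2^se^{-a}$.
\end{lemma}

\begin{proof}
By the minimax theorem, there is a probability distribution $\tau$ on subsets of $V$ such that $\sum_{T \subseteq S}\tau(T)p^{-|T|} \ge e^a$ for all $S \in \cS$. Take $\cG \coloneqq \{T : p^{|T|} \le 2^se^{-a}\tau(T)\}$.
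\end{proof}

\section{Extremal measures}\label{sec:extremal}

Fix $0 < \eta \le \min\{1/2, 1/d\}$ and let $\theta \coloneqq \eta/4$. In this section, $C$ may also depend on $\eta$. For a measure $\nu$ on $\{0,1\}^U$, define
\[
\Phi(\nu) \coloneqq 4D_\theta(\nu \,\|\, \mu) - D(\nu \,\|\, \mu).
\]
By~\ref{E4},
\begin{equation}\label{eq:Phi}
-D(\nu \,\|\, \mu) \le \Phi(\nu) \le -(1-\eta)D(\nu \,\|\, \mu).
\end{equation}
Given a nonempty $\cA \subseteq \{0,1\}^V$ and $c>0$, let $\Gamma(c)$ be the maximum of $\Phi(\nu) - c|S|$ over all $S \subseteq V$ and all probability measures $\nu$ on $\{0,1\}^{V \setminus S}$ such that $S \cup x \in \cA$ for every $x$ in the support of $\nu$. The maximum is attained by compactness, and we call an optimal pair $(S,\nu)$ \emph{$c$-extremal}. Testing with conditioned product measures and using~\ref{E2}, we get
\begin{equation}\label{eq:Gamma}
\log\mu(\cA \mid T \subseteq X) - c|T| \le \Gamma(c) \le 0 \qquad\text{for every } T \subseteq V.
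\end{equation}

\begin{proposition}\label{prop:extremal}
Let $(S,\nu)$ be $c$-extremal, let $L \coloneqq e^{2c}$, and suppose that $D(\nu \,\|\, \mu) \le 2q$, where $q \ge 1$. Let $z$ equal $1$ on $S$ and the mean of $\nu$ elsewhere. Then $z_i \le Lp$ for all $i \notin S$, and every $f$ of degree at most $d$ satisfies
\[
|\Ex_\nu f_S - f(z)| \le CL^d\rho_q(f_S).
\]
\end{proposition}

Fix a $c$-extremal pair $(S,\nu)$, and let $U \coloneqq V \setminus S$ and $L \coloneqq e^{2c}$. For the rest of this section, $X$ has law $\nu$, and $R$ is an independent $\theta$-random subset of $U$ with indicators $R_i$. Put
\[
\xi_i \coloneqq X_iR_i/\theta - p,
\]
so that $\Ex\xi_T = \Ex(X-p)_T$ for all $T \subseteq U$. For a function $\phi$ of $\xi$, write $\tilde\phi \coloneqq \Ex[\phi \mid X]$.

\begin{lemma}\label{lem:key}
Let $T \subseteq U$, let $\lambda_T \coloneqq 4(1-\theta)^{|T|}$, and let $\phi$ be a real function of $(\xi_i)_{i \notin T}$. Then
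\[
\Ex\bigl[X_T \exp(\lambda_T\tilde\phi)\bigr] \le (Lp)^{|T|} \cdot (\Ex e^\phi)^{\lambda_T}.
\]
In particular, $\Ex X_T \le (Lp)^{|T|}$.
\end{lemma}

\begin{proof}
For every $\nu' \ll \nu$, we have $\Phi(\nu') = 4D_\theta(\nu' \,\|\, \nu) - D(\nu' \,\|\, \nu) + \mathcal{L}(\nu')$, where
\[
\mathcal{L}(\nu') \coloneqq 4\Ex_R\Ex_{\nu'}\log\frac{\nu_R}{\mu_R} - \Ex_{\nu'}\log\frac{\nu}{\mu}
\]
is linear in $\nu'$. For small $|s|$, the measure $\nu + s(\nu'-\nu)$ is a competitor of $\nu$, and its divergences from $\nu$ are $O(s^2)$. Optimality therefore gives $\mathcal{L}(\nu') = \mathcal{L}(\nu) = \Phi(\nu)$.

Write $\ell \coloneqq \log(1/p)$. Suppose that $\nu' \ll \nu$ is supported on $\{T \subseteq X\}$. Removing the deterministic coordinates in $T$ lowers $D(\nu' \,\|\, \mu)$ by $\ell|T|$ and $D_\theta(\nu' \,\|\, \mu)$ by $\theta\ell|T|$. Hence $\Phi(\nu'_{U \setminus T}) = \Phi(\nu') + (1-\eta)\ell|T|$. As $(S \cup T, \nu'_{U \setminus T})$ is a competitor of $(S,\nu)$, we obtain
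\begin{equation}\label{eq:pin}
4D_\theta(\nu' \,\|\, \nu) - D(\nu' \,\|\, \nu) \le \bigl(c - (1-\eta)\ell\bigr)|T|.
\end{equation}

We first prove the last assertion. We may assume that $X$ is not almost surely empty. Let $a$ be the least number such that $\Ex X_T \le (e^ap)^{|T|}$ for all $T$. Choose a nonempty $T$ for which equality holds, and let $\nu' \coloneqq \nu(\cdot \mid T \subseteq X)$. By~\ref{E2}, we have $D(\nu' \,\|\, \nu) = (\ell-a)|T|$ and $D(\nu'_R \,\|\, \nu_R) \ge (\ell-a)|R \cap T|$. Now~\eqref{eq:pin} yields $(1-\eta)a \le c$, and so $a \le 2c$.

Next, let $T$ be arbitrary with $\Ex X_T>0$, and let $\nu'$ be as in~\eqref{eq:pin}. If $R$ meets $T$, we use the bound $D(\nu'_R \,\|\, \nu_R) \ge (\ell-2c)|R \cap T|$ that we have just justified. If $R$ misses $T$, we use $D(\nu'_R \,\|\, \nu_R) \ge \Ex_{\nu'}\phi - \log\Ex_\nu e^\phi$, which is~\ref{E1} for this fixed $R$. The event $R \cap T = \varnothing$ has probability $\lambda_T/4$ and is independent of $R \setminus T$. Averaging over $R$ and applying Jensen's inequality to the logarithm, we find that
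\[
4D_\theta(\nu' \,\|\, \nu) \ge \eta(\ell-2c)|T| + \lambda_T\bigl(\Ex_{\nu'}\tilde\phi - \log\Ex e^\phi\bigr).
\]
Together with~\eqref{eq:pin} and $\eta \le 1/2$, this gives
\[
\Ex_{\nu'}[\lambda_T\tilde\phi] - D(\nu' \,\|\, \nu) \le (2c-\ell)|T| + \lambda_T\log\Ex e^\phi.
\]
Maximising over $\nu'$ with the help of~\ref{E1} completes the proof.
\end{proof}

The next lemma contains the Poincar\'e inequality and its conditioned version. Here $\partial_i$ denotes the derivative with respect to $\xi_i$.

\begin{lemma}\label{lem:poincare}
Let $Q \subseteq U$ satisfy $|Q| \le d$, and let $h$ be a multilinear polynomial in $(\xi_i)_{i \notin Q}$. Then
\begin{align}
\Var h &\le \frac{2}{\theta}\sum_{i}\Ex[X_i(\partial_ih)^2], \label{eq:poincare}\\
\Ex[X_Qh^2] &\le 64(Lp)^{|Q|}\Ex h^2 + \frac{9}{\theta}\sum_{i \notin Q}\Ex[X_{Q \cup \{i\}}(\partial_ih)^2]. \label{eq:palm}
\end{align}
\end{lemma}

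\begin{proof}
Given $X$, the variables $\xi_i$ are independent, with variances at most $X_i/\theta$. By the Efron--Stein inequality,
\begin{equation}\label{eq:ES}
\Var(h \mid X) \le \theta^{-1}\sum_{i \notin Q}X_i\,\Ex[(\partial_ih)^2 \mid X].
\end{equation}
Apply Lemma~\ref{lem:key} with $T = \varnothing$ and $\phi = s(h - \Ex h)$, and compare the terms of order $s^2$ as $s \to 0$. This gives $\Var\tilde h \le \frac14\Var h$. Hence $\Var h \le \frac43\Ex\Var(h \mid X)$, and~\eqref{eq:poincare} follows.

For~\eqref{eq:palm}, we may assume that $\Ex h^2=1$. Let $\phi \coloneqq \log(1+h^2) \ge 0$, and note that $2 \le \lambda_Q \le 4$. If $\tilde h^2 > 8\Var(h \mid X)$, then Chebyshev's inequality shows that $|h| \ge |\tilde h|/2$ with conditional probability at least $1/2$, and therefore $\exp(\lambda_Q\tilde\phi) \ge \exp(2\tilde\phi) \ge \tilde h^2/4$. So in every case
\[
\Ex[h^2 \mid X] = \tilde h^2 + \Var(h \mid X) \le 4\exp(\lambda_Q\tilde\phi) + 9\Var(h \mid X).
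\]
Multiply by $X_Q$ and take expectations. As $\Ex e^\phi = 2$, Lemma~\ref{lem:key} and~\eqref{eq:ES} give~\eqref{eq:palm}.
\end{proof}

Let $\kappa_T$ and $P_T$ be the cumulants and the Appell polynomials of $\xi$. The $\kappa_T$ are also the cumulants of $X-p$.

\begin{lemma}\label{lem:appell}
Suppose that $|Q|+k \le d$, and let $h = \sum_Tb_TP_T$, where the sum is over the $k$-element subsets of $U \setminus Q$. Then $\Ex[X_Qh^2] \le C(Lp)^{|Q|+k}\|b\|_2^2$.
\end{lemma}

\begin{proof}
We use induction on $k$. The case $k=0$ is contained in Lemma~\ref{lem:key}. Let $k \ge 1$. By~\eqref{eq:appell}, we have $\Ex h=0$ and $\partial_ih = \sum_{T \ni i}b_TP_{T \setminus \{i\}}$. Since $\sum_i\sum_{T \ni i}b_T^2 = k\|b\|_2^2$, the inductive hypothesis and~\eqref{eq:poincare} give $\Ex h^2 \le C(Lp)^k\|b\|_2^2$. Substituting this into~\eqref{eq:palm}, and applying the inductive hypothesis to the sets $Q \cup \{i\}$, proves the lemma.
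\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extremal}]
The bound on $z_i$ is part of Lemma~\ref{lem:key}. We claim that, for $1 \le j \le d$, the vector $\kappa^{(j)} \coloneqq (\kappa_T)_{|T|=j}$, extended by zero to sets that meet $S$, lies in $CL^j\cK_j(q)$. We check the three conditions in turn.

First, $\kappa_T$ is a linear combination, with bounded coefficients, of products $\prod_{B \in \pi}\Ex(X-p)_B$ over partitions $\pi$ of $T$. Hence $|\kappa_T| \le C(Lp)^j$ by Lemma~\ref{lem:key}.

Second, fix $i \in U$ and let $h = \sum_Tb_TP_T$, where the sum is over the $(j-1)$-element subsets of $U \setminus \{i\}$. By~\eqref{eq:appell} and the independence of $R_i$ from everything else,
\begin{equation}\label{eq:dual}
\sum_Tb_T\kappa_{T \cup \{i\}} = \Ex[\xi_ih] = \Ex[(X_i-p)h].
\end{equation}
If $j \ge 2$, then $\Ex h=0$, and by Lemma~\ref{lem:appell} the right-hand side is at most
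\[
(\Ex X_i)^{1/2}(\Ex[X_ih^2])^{1/2} \le C(Lp)^{(j+1)/2}\|b\|_2.
\]
As $b$ is arbitrary, $\sum_{|T|=j,\,T \ni i}\kappa_T^2 \le C(Lp)^{j+1}$. For $j=1$, this follows from the first step.

Third, order $U$, let $u_i$ be as in~\ref{E3}, and suppose that $b$ is supported on sets whose elements all precede $i$. Then $h$ depends only on $R$ and the earlier coordinates of $X$, so~\eqref{eq:dual} equals $\Ex[(u_i-p)h]$, and $\Ex[u_ih^2] = \Ex[X_ih^2]$. Writing $u_i-p = (\sqrt{u_i}-\sqrt p)(\sqrt{u_i}+\sqrt p)$, we obtain
\[
\bigl(\Ex[(u_i-p)h]\bigr)^2 \le \Ex\, i_p(u_i) \cdot 2\Ex[(X_i+p)h^2] \le C(Lp)^j\|b\|_2^2 \cdot \Ex\, i_p(u_i).
\]
Therefore the sum of $\kappa_T^2$ over the $j$-element sets with largest element $i$ is at most $C(Lp)^j\,\Ex\,i_p(u_i)$. Summing over $i$ and using~\ref{E3} gives $\sum_{|T|=j}\kappa_T^2 \le C(Lp)^jq$. This proves the claim.

Finally,
\[
\Ex_\nu f_S = \sum_{T \subseteq U}\partial_Tf_S(p)\sum_{\pi}\prod_{B \in \pi}\kappa_B,
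\]
where $\pi$ ranges over the partitions of $T$. As $\kappa_{\{i\}} = z_i-p$, the partitions into singletons contribute exactly $f(z)$. The rest is a linear combination, with bounded coefficients, of the terms $\Lambda_{f_S}(\kappa^{(j_1)}, \dotsc, \kappa^{(j_l)})$ with $j_1 \ge 2$ and $j_1+\dotsb+j_l \le d$. By the claim, each of them is at most $CL^d\rho_q(f_S)$ in absolute value.
\end{proof}

\section{Upper bounds}\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:events}]
Let $\eta \coloneqq \min\{\eps/10, 1/d\}$ and $k \coloneqq \lceil 8/\eta \rceil$. For $0 \le j \le k$, let $L_j \coloneqq K^{2^j}$ and $c_j \coloneqq \frac12\log L_j$. Choose $C$ to be at least $2^k$ and the constant of Proposition~\ref{prop:extremal}, and large enough for the estimates below.

For $1 \le j \le k$ and an integer $1 \le a \le 3q$, let $\cS_{j,a}$ be the family of all sets $S$ with $|S|\log L_j \le \eta q$ for which there is an $L_j$-plan $(S,z)$ with the following two properties: $I(S,z) \le a$, and some measure on $\cA$ with mean $z$ satisfies~\eqref{eq:events} with $L=L_j$.

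Suppose that the theorem fails. A distribution on $\cS_{j,a}$ gives an $L_j$-strategy whose cost exceeds its spread by at most $a+2\eta q$. This cost must be larger than $(1+10\eta)q$, so the spread is at least $(1+8\eta)q-a$. Moreover, $2^{|S|} \le e^{\eta q}$ for all $S \in \cS_{j,a}$. By Lemma~\ref{lem:cover}, the family $\cS_{j,a}$ has a cover $\cG_{j,a}$ with
\[
\sum_{T \in \cG_{j,a}}p^{|T|} \le e^{a-(1+7\eta)q}.
\]

We now prune $\cA$. Start with $\cA' \coloneqq \cA$. As long as there are $j$, $a$, and $T \in \cG_{j,a}$ with
\begin{equation}\label{eq:prune}
0 < \mu(\cA' \mid T \subseteq X) \le e^{-(1-\eta)(a-1)},
\end{equation}
remove from $\cA'$ all its members that contain $T$. Each triple $(j,a,T)$ is used at most once. The total measure removed is therefore at most
\[
\sum_{j,a}e^{a-(1+7\eta)q-(1-\eta)(a-1)} \le 3qk \cdot e^{1-(1+4\eta)q} \le e^{-q}/2.
\]
Hence the final set satisfies $\mu(\cA') \ge e^{-q-1}$.

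Define $\Gamma$ with respect to $\cA'$, and let $(S_j,\nu_j)$ be $c_j$-extremal. By~\eqref{eq:Gamma}, we have $-q-1 \le \Gamma(c_j) \le 0$ for all $j$. Using $(S_j,\nu_j)$ as a competitor at the price $c_{j-1}$, we see that
\[
\Gamma(c_{j-1}) - \Gamma(c_j) \ge (c_j-c_{j-1})|S_j| = \tfrac14|S_j|\log L_j.
\]
Consequently, some $j \ge 1$ satisfies $|S_j|\log L_j \le 4(q+1)/k \le \eta q$. Fix this $j$, write $(S,\nu) \coloneqq (S_j,\nu_j)$, and let $z$ be as in Proposition~\ref{prop:extremal}. By~\ref{E3} and~\eqref{eq:Phi},
\[
I(S,z) \le D(\nu \,\|\, \mu) \le \frac{q+1}{1-\eta} \le 2q.
\]
Proposition~\ref{prop:extremal} now shows that $S \in \cS_{j,a}$ for $a \coloneqq \lfloor I(S,z) \rfloor+1$. Thus $S$ contains some $T \in \cG_{j,a}$.

Some member of $\cA'$ contains $S$, so $\mu(\cA' \mid T \subseteq X)>0$. On the other hand, \eqref{eq:Gamma} and~\eqref{eq:Phi} give
\[
\log\mu(\cA' \mid T \subseteq X) \le \Phi(\nu) - c_j(|S|-|T|) \le -(1-\eta)I(S,z) \le -(1-\eta)(a-1).
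\]
So~\eqref{eq:prune} holds for the final set $\cA'$, which is a contradiction.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\begin{proposition}\label{prop:lower}
There is a constant $C=C(d)$ such that the following holds for all $q \ge 1$ and $K \ge 2$. If some $K$-strategy of cost at most $q$ has $f(z) \ge t+CK^d\rho_q(f_S)$ for each of its plans, then
\[
\Pr\bigl(f(X) \ge t\bigr) \ge \exp\bigl(-q-C\sqrt{q\log K}\bigr).
\]
\end{proposition}

\begin{proof}
Let $\sigma$ be such a strategy, and let $s$ and $I_0$ be the largest values of $|S|$ and $I(S,z)$ among its plans. For each plan, Lemma~\ref{lem:plan} and Markov's inequality give $\mu_z(f \ge t) \ge 1/2$.

Write $d\mu_z/d\mu = p^{-|S|}X_Se^{\ell}$, where $\ell$ is the logarithmic likelihood ratio of the coordinates outside $S$. Under $\mu_z$, the variable $\ell$ is a sum of independent terms and has mean $I(S,z)$. The likelihood ratio of each coordinate lies in $[0,K]$, and on this interval $u\log^2u \le C\log K \cdot (u\log u-u+1)$. It follows that the variance of $\ell$ is at most $C\log K \cdot I(S,z)$. By Chebyshev's inequality, $\mu_z(\ell>I_1) \le 1/4$ for some $I_1 = I_0+C\sqrt{q\log K}$.

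Let $\phi_{S,z}$ be the density $d\mu_z/d\mu$ multiplied by the indicator of $\{f \ge t,\ \ell \le I_1\}$, and let $\phi$ be its average with respect to $\sigma$. Then $\phi$ vanishes unless $f \ge t$, and $\Ex_\mu\phi \ge 1/4$. Any two plans satisfy
\[
\Ex_\mu[\phi_{S,z}\phi_{S',z'}] \le e^{I_1}p^{-|S'|}\mu_z(S' \subseteq X) \le e^{I_1}K^sp^{-|S \cap S'|}.
\]
For fixed $S$, the average of $p^{-|S \cap S'|}$ over $S'$ is at most $\sum_{T \subseteq S}p^{-|T|}\sigma(T \subseteq S') \le 2^se^{\spr(\sigma)}$. Hence
\[
\log\Ex_\mu\phi^2 \le \spr(\sigma)+I_1+s\log(2K) \le q+C\sqrt{q\log K}.
\]
The assertion follows, as $\Pr(f(X) \ge t) \ge (\Ex_\mu\phi)^2/\Ex_\mu\phi^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All plans of a strategy of cost at most $(1+\eps)q$ satisfy $|S| \le (1+\eps)q/\log 4 \le q$. Apply Theorem~\ref{thm:events} with $K=2$ and $\cA=\{f \ge t\}$. Every measure on $\cA$ has $\Ex_\nu f \ge t$, so $\Psi_L(t-C\rho) \le (1+\eps)q$ when $L$ and $C$ are large enough. This gives the first inequality.

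If the second inequality failed, there would be a $K$-strategy with $K \le L$ and cost at most $q' \coloneqq q/(1+\eps)$ whose plans all satisfy $f(z) \ge t+C\rho$. Proposition~\ref{prop:lower} would then give $q \le q'+O_d(\sqrt{q'\log L})$, which is false for $q \ge C$.
\end{proof}

\section{Induced subgraph counts}

In this section we prove Theorem~\ref{thm:induced}. Now $V=E(K_n)$ and $d=\binom{v_H}{2}$, and constants may depend on $H$, $\gamma$, $\delta$, and $\eps$. It is convenient to count labelled copies, so we let
\[
Y \coloneqq \sum_{\varphi}\prod_{e \in H}X_{\varphi(e)}\prod_{e \notin H}(1-X_{\varphi(e)}),
\]
where $\varphi$ ranges over the injections of $V(H)$ into $[n]$. All subgraphs of $H$ considered below have no isolated vertices. Put $g \coloneqq \min\{n,M\}$, so that $1 \le M/g \le g$, and let
\[
E_J \coloneqq n^{v_J}p^{e_J} \qquad\text{and}\qquad N_J \coloneqq (M/g)^{v_J-\alpha_J^*}g^{\alpha_J^*}.
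\]
Note that $\Ex Y = (1+o(1))E_H$.

\subsection{Planted subgraphs}

We use two known results.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} A graph $S \subseteq K_n$ admits at most $(2e_S)^{v_J-\alpha_J^*}\min\{2e_S,n\}^{2\alpha_J^*-v_J}$ embeddings of a nonempty graph $J$; see~\cite{JOR} or \cite[Theorem~3.8]{CHMS}.
\item\label{F2} A nonempty $J \subseteq H$ satisfies $e_J \le \Delta(v_J-\alpha_J^*)$, with equality if and only if $J \in \cJ$; see \cite[Lemma~3.5]{CHMS}. As $2\alpha_J^*$ is an integer, the difference is otherwise at least $1/2$.
\end{enumerate}
In particular, if $J=H[A,B] \in \cJ$, where $B=N(A)$, then $\alpha_J^*=|B|$ and $N_J=(M/g)^{|A|}g^{|B|}$. The next fact is essentially \cite[Lemma~4.5]{CHMS}.

\begin{fact}\label{fact:N}
There is a constant $\beta \in (0,1]$ such that $g \ge p^{-\beta}$ and every nonempty $J \subseteq H$ satisfies $N_J \le E_J$, and $N_J \le p^\beta E_J$ if $J \notin \cJ$. Moreover, $N_J=E_J$ if $J=H[A,B] \in \cJ$ and $|A|=r|B|$.
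\end{fact}

\begin{proof}
If $p \ge n^{-1/\Delta}$, then $g=n$ and $N_J/E_J=p^{\Delta(v_J-\alpha_J^*)-e_J}$, so everything follows from~\ref{F2}. Otherwise, $g=M$ and $p=n^{-1/\Delta-\zeta}$ with $0<\zeta \le \eps_H-\gamma$, and
\[
\log_n(N_J/E_J) = -(v_J-\alpha_J^*-e_J/\Delta)+\zeta(e_J-r\Delta\alpha_J^*).
\]
For $J \in \cJ$, this equals $\zeta\Delta(|A|-r|B|) \le 0$. For $J \notin \cJ$, it is at most $-1/(2\Delta)$ if $e_J \le r\Delta\alpha_J^*$, and at most $-\gamma(e_J-r\Delta\alpha_J^*)$ otherwise. Finally, if $|A|=r|B|$, then $g^{|B|}=E_J \ge n^{\gamma e_J}$, because $p \ge n^{-1/m(H)+\gamma}$. As $p \ge n^{-2}$, the fact follows.
\end{proof}

Let $S \subseteq K_n$ have at most $xM$ edges, where $x \ge 1$, and let $D \ge 1$. Call a vertex a \emph{hub} if its degree in $S$ is at least $g/D$. There are at most $2xDM/g$ hubs. For an injection $\varphi$, let $J_\varphi$ be the subgraph formed by the edges of $H$ that $\varphi$ maps into $S$, and give $\varphi$ the \emph{weight} $p^{e_H-e(J_\varphi)}$. Call $\varphi$ \emph{centred} if $J_\varphi$ is empty, or if $J_\varphi=H[A,N(A)] \in \cJ$ and $\varphi(A)$ consists of hubs.

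\begin{lemma}\label{lem:centred}
The total weight of all injections is at most $Cx^{v_H}E_H$. The total weight of those that are not centred is at most $Cx^{v_H}(p^\beta+1/D)E_H$.
\end{lemma}

\begin{proof}
By~\ref{F1}, the injections with $J_\varphi=J \ne \varnothing$ have total weight at most $Cx^{v_H}N_JE_H/E_J$. In view of Fact~\ref{fact:N}, it remains to bound the number of embeddings of $J=H[A,B] \in \cJ$ into $S$ that map a given $a \in A$ to a vertex that is not a hub.

Fix a neighbour $b$ of $a$. As $r<1$, every nonempty $A' \subseteq A$ has more than $|A'|$ neighbours. By Hall's theorem, $J$ contains a matching that covers $A$ and avoids $b$. This matching has at most $(2xM)^{|A|}$ embeddings. After that, $b$ has at most $g/D$ possible images, and every remaining vertex of $B$ has at most $\min\{n,e_S\} \le xg$. The product of these bounds is at most $Cx^{v_H}N_J/D$.
\end{proof}

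\begin{lemma}\label{lem:small-radius}
Let $\beta' \coloneqq \beta/(5v_H)$. If $n$ is large and both $e_S$ and $q \ge 1$ are at most $M\log^2(1/p)$, then $\hat\rho_q(Y_S) \le p^{\beta'}E_H$.
\end{lemma}

\begin{proof}
Take $x \coloneqq \log^2(1/p)$ and $D \coloneqq p^{-\beta/(2v_H)}$. Let $h$ be the sum of the monomials $\prod_{e \in H \setminus J_\varphi}X_{\varphi(e)}$ over the centred $\varphi$ that map no non-edge of $H$ into $S$. Every monomial of $Y_S-h$ either comes from an injection that is not centred or contains a variable of a non-edge. By Lemmas~\ref{lem:rho} and~\ref{lem:centred},
\begin{equation}\label{eq:remainder}
\hat\rho_q(Y_S-h) \le Cx^{v_H}(p+p^\beta+1/D)E_H.
\end{equation}

Next, we bound $\partial_Th(p)$ for $T \neq \varnothing$. Group the contributing injections according to $J \coloneqq J_\varphi=H[A,B]$, the nonempty graph $F \subseteq H \setminus J$ that is mapped onto $T$, and the restriction of $\varphi$ to $V(F)$. There are boundedly many groups. If $J$ is empty, we take $A=B=\varnothing$ and $N_J=1$. All edges of $H$ that meet $A$ belong to $J$, so $V(F)$ misses $A$. Each vertex of $A$ has at most $2xDM/g$ possible images, and then each vertex of $B' \coloneqq B \setminus V(F)$ has at most $xg$. Hence, with $J' \coloneqq J \cup F$, the group contributes at most
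\begin{equation}\label{eq:group}
C(xD)^{v_H} \cdot (M/g)^{|A|}g^{|B'|} \cdot E_H/E_{J'}.
\end{equation}
The union of $B'$ with an independent set of $F$ is independent in $J'$. So $\alpha_{J'}^* \ge |B'|+\alpha_F$, where $\alpha_F \le v_F-1$ is the independence number of $F$. As $1 \le M/g \le g$, we get
\[
N_{J'} \ge (M/g)^{|A|+v_F-\alpha_F}g^{|B'|+\alpha_F} \ge (M/g)^{|A|}g^{|B'|} \cdot Mg^{\alpha_F-1}.
\]
If $J' \notin \cJ$, then $E_{J'} \ge p^{-\beta}N_{J'}$. If $J' \in \cJ$, then $F$ is bipartite and $e_F=e_{J'}-e_J$ is a positive multiple of $\Delta \ge 2$; thus $\alpha_F \ge 2$, and $g^{\alpha_F-1} \ge p^{-\beta}$. In both cases, \eqref{eq:group} is at most $C(xD)^{v_H}p^\beta E_H/M$. Since $h(p) \le Cx^{v_H}E_H$, Lemma~\ref{lem:rho} gives
\[
\hat\rho_q(h) \le Cx^{v_H+1}p^{\beta/4}E_H.
\]
Together with~\eqref{eq:remainder}, this proves the lemma.
\end{proof}

\subsection{The upper-tail probability}

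\begin{proof}[Proof of Theorem~\ref{thm:induced}]
Let $t \coloneqq (1+\delta)\Ex Y$ and $q \coloneqq -\log\Pr(Y \ge t)$.

\medskip\noindent\textit{Step 1: $\psi(\delta+\eps)=O(M\log(1/p))$.}
Take $J=H[A,B] \in \cJ$ with $|A|=r|B|$, and let $C'$ be a large constant. Let $G$ be the blow-up of $J$ in which the vertices of $A$ become classes of size $\lceil C'M/g \rceil$ and those of $B$ become classes of size $\lfloor g/(2v_H) \rfloor$. Then $e_G=O(M)$ and $v_G \le (1/2+o(1))n$. Consider the injections that map each vertex of $J$ into its class and all other vertices outside $G$. They map no non-edge of $H$ into $G$. Since $N_J=E_J$, they contribute at least $cC'E_H$ to $Y_G(p)$, where $c>0$ depends only on $H$. So $G$ is an induced $(\delta+\eps)$-seed if $C'$ is large, and $\psi(\delta+\eps) \le e_G\log(1/p)$.

\medskip\noindent\textit{Step 2: the lower bound on the probability.}
Let $G$ attain $\psi(\delta+\eps)$. Consider the $2$-strategy $\sigma$ in which $S$ is a uniformly random copy of $G$ and $z_e=p$ for all $e \notin S$. If $T$ is isomorphic to some $F \subseteq G$, then by symmetry
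\[
\sigma(T \subseteq S) \le 2^{e_G}p^{|T|}/\Ex X_F,
\]
and otherwise $\sigma(T \subseteq S)=0$. Hence $\cost(\sigma) \le \psi(\delta+\eps)+e_G\log 8$. Every plan has $Y(z) \ge t+\eps\Ex Y$. By Step~1, Lemma~\ref{lem:small-radius}, and Proposition~\ref{prop:lower},
\begin{equation}\label{eq:step2}
q \le \psi(\delta+\eps)+o\bigl(M\log(1/p)\bigr)=O\bigl(M\log(1/p)\bigr).
\end{equation}

\medskip\noindent\textit{Step 3: the upper bound on the probability.}
Let $C_0$ be the constant of Theorem~\ref{thm:events} for the parameters $d$ and $\eps/2$. Apply that theorem to the event $\{Y \ge t\}$, with $q_0 \coloneqq \max\{q,C_0\}$ in place of $q$ and with $K \coloneqq p^{-\beta'/(2dC_0)}$. We obtain an $L$-strategy $\sigma$ of cost at most $(1+\eps/2)q_0$, where $L^d \le p^{-\beta'/2}$. By~\eqref{eq:step2}, each of its plans satisfies
\begin{equation}\label{eq:size}
e_S \le 2q_0/\log K \le xM
\end{equation}
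for some constant $x \ge 1$. Inequality~\eqref{eq:events} and Lemmas~\ref{lem:plan} and~\ref{lem:small-radius} now give $Y_S(p) \ge t-o(E_H)$.

If $e_S \le M/2$, then~\ref{F1} and Fact~\ref{fact:N} show that the injections with $J_\varphi \neq \varnothing$ have total weight $O(e_S/M) \cdot E_H$. As this weight bounds $Y_S(p)-\Ex Y$ from above, every plan has $e_S=\Omega(M)$. It follows from~\eqref{eq:size} that $q_0=\Omega(M\log(1/p))$. Hence $q=q_0=\Theta(M\log(1/p))$, and~\eqref{eq:step2} gives the second inequality of the theorem.

To prove the first, define hubs with $D \coloneqq \log(1/p)$, and let $G(S)$ consist of the edges of $S$ that contain a hub. A centred injection that maps no non-edge of $H$ into $S$ contributes the same amount to $Y_{G(S)}(p)$ as to $Y_S(p)$. By Lemma~\ref{lem:centred}, the graph $G(S)$ is therefore an induced $(\delta-\eps)$-seed. It has at most $xM$ edges, at most $2xg$ non-isolated vertices, and a vertex cover of size at most $2xDM/g$. After relabelling, its edges lie in a fixed set of at most $4x^2DM$ pairs. So the number of possible isomorphism types of $G(S)$ is at most
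\[
(4exD)^{xM}=\exp\bigl(O(M\log\log(1/p))\bigr)=e^{o(q)}.
\]
Each type that occurs has a subgraph $F$ with $\Ex X_F \le e^{-\psi(\delta-\eps)}$. Under $\sigma$, the probability that $S$ contains a copy of $F$ is at most $e^{\spr(\sigma)}\Ex X_F$. Summing over the types, we conclude that
\[
1 \le \exp\bigl(o(q)+\spr(\sigma)-\psi(\delta-\eps)\bigr).
\]
Thus $\psi(\delta-\eps) \le (1+\eps/2+o(1))q$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} R.~Adamczak and R.~Lata\l a, Tail and moment estimates for chaoses generated by symmetric random variables with logarithmically concave tails, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 48 (2012), 1103--1136.

\bibitem{ALWZ} R.~Alweiss, S.~Lovett, K.~Wu, and J.~Zhang, Improved bounds for the sunflower lemma, \emph{Ann. of Math.} 194 (2021), 795--815.

\bibitem{AJKPV} N.~Anari, V.~Jain, F.~Koehler, H.~T.~Pham, and T.-D.~Vuong, Entropic independence: optimal mixing of down-up random walks, \emph{Proc. 54th ACM STOC} (2022).

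\bibitem{Aug} F.~Augeri, Nonlinear large deviation bounds with applications to Wigner matrices and sparse Erd\H{o}s--R\'enyi graphs, \emph{Ann. Probab.} 48 (2020), 2404--2448.

\bibitem{Aus18} T.~Austin, Measure concentration and the weak Pinsker property, \emph{Publ. Math. IH\'ES} 128 (2018), 1--119.

\bibitem{Aus19} T.~Austin, The structure of low-complexity Gibbs measures on product spaces, \emph{Ann. Probab.} 47 (2019), 4002--4023.

\bibitem{BK} K.~Balasubramanian and S.~Kasiviswanathan, A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures, arXiv:2610.07728.

\bibitem{BB} A.~Basak and R.~Basu, Upper tail large deviations of regular subgraph counts in Erd\H{o}s--R\'enyi graphs in the full localized regime, \emph{Comm. Pure Appl. Math.} 76 (2023), 3--72.

\bibitem{BaKa} A.~Basak and S.~Karmakar, Upper tail bounds for irregular graphs, arXiv:2503.05311.

\bibitem{CC} E.~A.~Carlen and D.~Cordero-Erausquin, Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities, \emph{Geom. Funct. Anal.} 19 (2009), 373--405.

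\bibitem{Cha} S.~Chatterjee, The missing log in large deviations for triangle counts, \emph{Random Structures Algorithms} 40 (2012), 437--451.

\bibitem{CD} S.~Chatterjee and A.~Dembo, Nonlinear large deviations, \emph{Adv. Math.} 299 (2016), 396--450.

\bibitem{Coh} A.~Cohen Antonir, The upper tail problem for induced 4-cycles in sparse random graphs, \emph{Random Structures Algorithms} 64 (2024), 401--459.

\bibitem{CHMS} A.~Cohen Antonir, M.~Harel, F.~Mousset, and W.~Samotij, Upper tails for irregular graphs beyond the mean-field regime, arXiv:2606.14564.

\bibitem{CDP} N.~A.~Cook, A.~Dembo, and H.~T.~Pham, Regularity method and large deviation principles for the Erd\H{o}s--R\'enyi hypergraph, \emph{Duke Math. J.} 173 (2024), 873--946.

\bibitem{DW} G.~Dai and K.~Wang, Sparsity-adaptive concentration inequalities for random polynomials, arXiv:2606.24090.

\bibitem{DK} R.~DeMarco and J.~Kahn, Tight upper tail bounds for cliques, \emph{Random Structures Algorithms} 41 (2012), 469--487.

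\bibitem{Eld} R.~Eldan, Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations, \emph{Geom. Funct. Anal.} 28 (2018), 1548--1596.

\bibitem{FKNP} K.~Frankston, J.~Kahn, B.~Narayanan, and J.~Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021), 475--495.

\bibitem{HMS} M.~Harel, F.~Mousset, and W.~Samotij, Upper tails via high moments and entropic stability, \emph{Duke Math. J.} 171 (2022), 2089--2192.

\bibitem{Jan} S.~Janson, Poisson approximation for large deviations, \emph{Random Structures Algorithms} 1 (1990), 221--229.

\bibitem{JOR} S.~Janson, K.~Oleszkiewicz, and A.~Ruci\'nski, Upper tails for subgraph counts in random graphs, \emph{Israel J. Math.} 142 (2004), 61--92.

\bibitem{KLLM} P.~Keevash, N.~Lifshitz, E.~Long, and D.~Minzer, Hypercontractivity for global functions and sharp thresholds, \emph{J. Amer. Math. Soc.} 37 (2024), 245--279.

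\bibitem{KV} J.~H.~Kim and V.~H.~Vu, Concentration of multivariate polynomials and its applications, \emph{Combinatorica} 20 (2000), 417--434.

\bibitem{KS} G.~Kozma and W.~Samotij, Lower tails via relative entropy, \emph{Ann. Probab.} 51 (2023), 665--698.

\bibitem{KP} M.~Kwan and H.~T.~Pham, Nonlinear lower-tail large deviations at criticality, arXiv:2610.10233.

\bibitem{Lat} R.~Lata\l a, Estimates of moments and tails of Gaussian chaoses, \emph{Ann. Probab.} 34 (2006), 2315--2331.

\bibitem{LZ} S.~Li and I.~Zadik, Functional inequalities from the fundamental limits of Bayesian estimation, arXiv:2611.05831.

\bibitem{Mel} R.~Meller, Moment estimates for chaoses with regular moment growth, arXiv:2610.05829.

\bibitem{Tal} M.~Talagrand, Are many small sets explicitly small?, \emph{Proc. 42nd ACM STOC} (2010), 13--36.

\end{thebibliography}

\end{document}
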